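\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title{Uniqueness for $k$-Hessian equations\\ with general measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the comparison principle for $k$-convex solutions to
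\[\sigma_k(D^2u)-b(x,u)=\mu,\qquad 2\le k\le n/2,\]
where $\mu$ is an arbitrary Radon measure and the lower-order term is nondecreasing in $u$, possibly zero. In particular, the solution to the Dirichlet problem for the $k$-Hessian measure constructed by Trudinger and Wang is unique, with no assumption relating $\mu$ to capacity. We also obtain an $L^1$-contraction estimate for the lower-order term and, for $k<n/2$, a stability estimate in the optimal Marcinkiewicz space. The main step is a Kato-type formula on the set where the solutions are infinite.
\end{abstract}

\section{Introduction}

Nonlinear elliptic equations with measure data are solved by approximating the datum. If the measure charges sets of zero capacity, the solution is infinite at the very points where that part of the datum lives, and the usual tests cannot decide whether different approximations have the same limit. We settle this question for the $k$-Hessian equation
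\begin{equation}\label{eq:dir}
\sigma_k(D^2u)=\mu\quad\text{in }\Omega,\qquad u=\vp\quad\text{on }\partial\Omega .
\end{equation}
Here $\Omega\subset\rn$ is bounded and $\sigma_k(D^2u)$ is the $k$-th elementary symmetric function of the eigenvalues of the Hessian. For $k=1$ this is the Poisson equation and for $k=n$ the Monge--Amp\`ere equation. Our comparison estimates resemble the scheme by which Chlebicka~\cite{Ch} compares gradients of solutions to problems with a lower-order term.

Classical solvability of~\eqref{eq:dir} is due to Caffarelli, Nirenberg and Spruck~\cite{CNS}, and continuous weak solutions were studied in~\cite{Tr}. Trudinger and Wang~\cite{TW1,TW2,TW3} attached a measure $\mu_k[u]$ to every $k$-convex function, proved that it depends weakly continuously on $u$, and solved~\eqref{eq:dir} for measures. Labutin~\cite{Lab} estimated the solutions by Wolff potentials. These results underlie the theory of Hessian equations of Lane--Emden type~\cite{PV}.

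\medskip

\textbf{On the results.} For $k=1$ uniqueness follows from linearity. For $k>n/2$ all $k$-convex functions are continuous and the comparison principle of~\cite{TW1} applies. In the remaining range $2\le k\le n/2$ uniqueness is known for integrable data, for measures continuous with respect to the $k$-Hessian capacity, and for combinations of Dirac masses, see~\cite{TW2,TW3}. The comparison principle is still used under the capacity restriction, e.g.\ in~\cite[Theorem~2.2]{DWZ}. For a general measure the estimates of~\cite{Lab} compare two solutions only up to a multiplicative constant. To our knowledge uniqueness has remained open, for instance for the natural measure on a Cantor set of dimension less than $n-2k$.

The corresponding statement for the complex Monge--Amp\`ere operator is false, see Remark~\ref{rem:complex}. So a proof cannot rely only on the formal properties that the two theories share.

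\medskip

\textbf{Main result.} We show that for all $k$-convex functions $u,v$
\begin{equation}\label{intro:comp}
\mu_k[u]\le\mu_k[v]\ \text{ in }\Omega\quad\text{and}\quad v\le u\ \text{ at }\partial\Omega
\qquad\Longrightarrow\qquad v\le u\ \text{ in }\Omega .
\end{equation}
As a consequence, \eqref{eq:dir} is well posed for every finite nonnegative measure. The new ingredient is the identity
\begin{equation}\label{intro:kato}
\mu_k[\max\{u,v\}]=\mu_k[u]\wedge\mu_k[v]\qquad\text{on }\ \{u=v=-\infty\},
\end{equation}
where $\wedge$ is the minimum of two measures. For $k=1$ it corresponds to the concentrated part of the Kato inequality of Brezis and Ponce~\cite{BP}.

\medskip

\textbf{Lower-order terms.} A monotone lower-order term can be estimated by the datum separately from the leading part. This goes back to~\cite{BS} and is the first step in~\cite[Section~4.2]{Ch}. Thanks to~\eqref{intro:kato} the same holds for Hessian equations with general measures. If $u,v$ solve $\sigma_k(D^2\cdot)-b(x,\cdot)=\omega_1,\omega_2$, respectively, and have the same boundary values, then
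\[\|b(\cdot,u)-b(\cdot,v)\|_{L^1(\Omega)}\le|\omega_1-\omega_2|(\Omega).\]

\medskip

\textbf{Methods and challenges.} In~\cite[Section~4.2]{Ch}, which builds on~\cite{BGV,DP}, two solutions are compared in two steps. First, the energy of their difference, divided by a zero-order quantity, is bounded by the mass of the datum. Then the denominator is removed by a Young-type splitting, at the price of a lower-order term whose integrability is known separately. A similar pattern appears here with the energies
\[e_j=\frac{\langle T_{j-1}(D^2(u+v))\,\eta,\eta\rangle}{|u+v|},\qquad \eta=\frac{u\,Dv-v\,Du}{u+v},\qquad j=1,\dots,k,\]
where $T_{j-1}$ is the linearization of $\sigma_j$. In our setting the separate integrability comes from $k$-convexity~\cite{TW2}, so the term $b$ is allowed to vanish.

The main difficulty is that $T_{k-1}$ may degenerate, so smallness of $e_k$ on a ball does not make $\eta$ small there. We find matrix fields $S_j$, with trace $(n-j)e_j$, which behave like stationary $(n-j)$-dimensional varifolds when $e_{j+1}$ is small. If they were nontrivial, their mass would grow almost like $R^{n-j}$, whereas $k$-convexity allows only $R^{n-2j}$. This lets us descend from $e_k$ to $e_1$ and shows that blow-ups of $u$ and $v$ at a typical common pole are proportional.

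Several ideas come from elsewhere. Studying the quotient of two potentials is classical in linear theory~\cite{Doob}. Descending through mixed energies is familiar from~\cite{Bl}, and the growth argument is a form of the monotonicity formula~\cite{All}. Section~\ref{ssec:max} adapts arguments from pluripotential theory~\cite{BT,Ceg,Dem}, and Lemma~\ref{lem:alg} rests on a computation from~\cite{LT}.

\medskip

\textbf{Organization of the paper.} Section~\ref{sec:results} states the theorems, and Section~\ref{sec:prelim} lists the published results we use. Section~\ref{sec:aux} contains the comparison estimates and the proof of~\eqref{intro:kato}. The theorems are deduced in Section~\ref{sec:proofs}. Algebraic and measure-theoretic facts are collected in the Appendix.

\section{The results}\label{sec:results}

We write $B_r(x)$ for an open ball, $B_r=B_r(0)$, and $(f)_B$ for the mean of $f$ over $B$. The letters $c,C$ denote positive constants that may change between occurrences. The class $\Phi^k(\Omega)$ of $k$-convex functions and the measures $\mu_k[u]$ are recalled in Section~\ref{ssec:setting}. An inequality between measures holds \emph{on} a Borel set if it holds for their restrictions to this set. The Marcinkiewicz quasinorm is $\|f\|_{\mathcal M^q}=\sup_{\lambda>0}\lambda|\{|f|>\lambda\}|^{1/q}$.

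\medskip

\noindent\textbf{Assumption (Ak)}

The set $\Omega\subset\rn$ is open and bounded, and $2\le k\le n/2$. The function $b:\Omega\times\R\to\R$ is Carath\'eodory and nondecreasing in the second variable. Given a signed Radon measure $\omega$, a solution to
\begin{equation}\label{eq:main}
\sigma_k(D^2u)-b(x,u)=\omega\quad\text{in }\Omega
\end{equation}
is a function $u\in\Phi^k(\Omega)$ with $b(\cdot,u)\in L^1_{loc}(\Omega)$ and $\mu_k[u]=b(\cdot,u)\,dx+\omega$.

\medskip

Poles may accumulate at $\partial\Omega$, so we use a weak form of the boundary inequality.

\begin{defi}\label{def:bdry}
For $u,v\in\Phi^k(\Omega)$ we write $v\preceq u$ if there are nonpositive $\psi_l\in\Phi^k(\Omega)$, tending to $0$ in $L^1_{loc}(\Omega)$, and compact sets $K_l\subset\Omega$ such that $v+\psi_l\le u$ in $\Omega\setminus K_l$.
\end{defi}

This relation is transitive. The choice $\psi_l=-1/l$ shows that it follows from the usual condition $\liminf_{x\to\partial\Omega}(u-v)\ge0$.

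\medskip

\noindent\textbf{Main results}

Assumption (Ak) is in force from now on.

\begin{theo}[Comparison principle]\label{theo:comp}
Let $u$ and $v$ solve~\eqref{eq:main} with data $\omega_1$ and $\omega_2$, respectively. If $\omega_1\le\omega_2$ and $v\preceq u$, then $v\le u$ in $\Omega$. In particular, \eqref{intro:comp} holds for all $u,v\in\Phi^k(\Omega)$.
\end{theo}

This is a special case of the following estimates.

\begin{theo}[Contraction and stability]\label{theo:stab}
Let $u$ and $v$ solve~\eqref{eq:main} with data $\omega_1$ and $\omega_2$, respectively. Suppose $v\preceq u$ and set $\fm=(\omega_1-\omega_2)^+(\Omega)$. Then
\begin{itemize}
\item[(i)] $\int_\Omega\big(b(x,v)-b(x,u)\big)^+dx\le\fm$;
\item[(ii)] $\|(v-u)^+\|_{\mathcal M^k(\Omega)}\le(\diam\Omega)^2\,\fm^{1/k}$;
\item[(iii)] $\|(v-u)^+\|_{\mathcal M^{nk/(n-2k)}(\Omega)}\le c(n,k)\,\fm^{1/k}$, provided $k<n/2$.
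\end{itemize}
\end{theo}

Both theorems follow from a local statement.

\begin{theo}[Kato-type formula]\label{theo:kato}
Let $u,v\in\Phi^k(\Omega)$, $w=\max\{u,v\}$, and $P=\{u=v=-\infty\}$. Then
\[\mu_k[w]\ge\mu_k[u]\ \text{ on }\{u\ge v\}\setminus P,\qquad
\mu_k[w]\ge\mu_k[v]\ \text{ on }\{u<v\},\qquad
\mu_k[w]=\mu_k[u]\wedge\mu_k[v]\ \text{ on }P.\]
\end{theo}

Our last theorem concerns~\eqref{eq:dir}. The boundary condition is understood as in Definition~\ref{def:dir}. Every solution that attains $\vp$ continuously satisfies it.

\begin{theo}[Well-posedness]\label{theo:dir}
Let $\Omega$ be a smooth, uniformly $(k-1)$-convex domain and $\vp\in C(\partial\Omega)$. For every finite nonnegative Borel measure $\mu$ on $\Omega$, problem~\eqref{eq:dir} has exactly one solution $u[\mu,\vp]$. Moreover, if $\omega_i$ are finite nonnegative measures with $\int\phi\,d\omega_i\to\int\phi\,d\mu$ for all bounded $\phi\in C(\Omega)$, then $u[\omega_i,\vp]\to u[\mu,\vp]$ in $L^1_{loc}(\Omega)$.
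\end{theo}

\section{Preliminaries}\label{sec:prelim}

\subsection{The Hessian setting}\label{ssec:setting}

The cones $\Gamma_j$ and the Newton tensors $T_j$ are described in Appendix~\ref{app:alg}. A smooth function is $k$-convex if its Hessian takes values in $\Gamma_k$. The class $\Phi^k(\Omega)$ consists of the locally integrable subharmonic functions $u:\Omega\to[-\infty,\infty)$ whose mollifications $u_\ve$ are $k$-convex. We use radial mollifiers, so $u_\ve\downarrow u$ at every point. The class $\Phi^k(\Omega)$ is a convex cone closed under maxima. Each of its sequences bounded in $L^1_{loc}$ has a subsequence converging in $L^1_{loc}$ to an element of $\Phi^k(\Omega)$. See~\cite[Section~2]{TW2}.

\begin{prop}[Weak continuity, {\cite[Theorem~1.1]{TW2}}]\label{prop:weak}
In every dimension $n\ge k$, each $u\in\Phi^k(\Omega)$ has a nonnegative Radon measure $\mu_k[u]$ with the following properties. If $u\in C^2$, then $\mu_k[u]=\sigma_k(D^2u)\,dx$. If $u_i,u\in\Phi^k(\Omega)$ and $u_i\to u$ in $L^1_{loc}$, then $\mu_k[u_i]\to\mu_k[u]$ weakly.
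\end{prop}

By mollification, $\mu_k$ is local on open sets, $\mu_k[u+v]\ge\mu_k[u]+\mu_k[v]$, and
\begin{equation}\label{scaling}
\mu_k[t\,u(r\,\cdot)+a](E)=t^kr^{2k-n}\mu_k[u](rE)\qquad\text{for }t,r>0,\ a\in\R.
\end{equation}
The tensors $T_j(D^2f)$ are divergence free. Hence for smooth $f,g$ and $\phi\in C_c^\infty$
\begin{equation}\label{ibp}
\int\phi\,\big(\sigma_k(D^2f)-\sigma_k(D^2g)\big)\,dx=\int(f-g)\,\cT:D^2\phi\,dx,
\qquad \cT=\int_0^1T_{k-1}\big(D^2(tf+(1-t)g)\big)\,dt .
\end{equation}
Applying this to mollifications we see that, if $u,w\in\Phi^k(\Omega)$ agree outside a compact set $K$, then
\begin{equation}\label{mass}
\int\phi\,d\mu_k[u]=\int\phi\,d\mu_k[w]\qquad\text{for all }\phi\in C_c^\infty(\Omega)\text{ equal to $1$ near }K.
\end{equation}

\begin{prop}[Integral estimates, {\cite[Sections~3 and~4]{TW2}}]\label{prop:TW}
Let $f\le0$ be smooth and $k$-convex in $B_{2R}$, let $\Lambda=(|f|)_{B_{2R}}$ and $q\ge0$. Then, with $c=c(n,k,q)$,
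\begin{align}
\int_{B_R}\sigma_j(D^2f)\,dx&\le cR^{n-2j}\Lambda^j&&\text{if }0\le j\le k,\label{TWa}\\
\int_{B_R}|f|^q\sigma_j(D^2f)\,dx&\le cR^{n-2j}\Lambda^{j+q}&&\text{if }0\le j<k,\ \ q(n-2k)<n(k-j),\label{TWb}\\
\int_{B_R}|Df|^q\sigma_j(D^2f)\,dx&\le cR^{n-2j-q}\Lambda^{j+q}&&\text{if }0\le j<k,\ \ q(n-k)<n(k-j).\label{TWc}
\end{align}
\end{prop}

We fix once and for all an exponent $p$ with $1<p<n/(n-k)$. Then~\eqref{TWb} applies with $q=p$ for $j\le k-1$, and~\eqref{TWc} applies with $q=2p$ for $j\le k-2$.

\begin{prop}[Potential estimate, \cite{Lab}]\label{prop:Lab}
If $u\le0$ is $k$-convex in $B_{3R}(x)$, then, with $c=c(n,k)$,
\[|u(x)|\le c\int_0^{2R}\Big(\frac{\mu_k[u](B_t(x))}{t^{n-2k}}\Big)^{1/k}\frac{dt}{t}+c\inf_{B_R(x)}|u|.\]
\end{prop}

We need a version with a truncated potential.

\begin{coro}\label{coro:Lab}
If $u\le0$ is $k$-convex in $B_{8R}$ and $0<r\le R/2$, then
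\[\inf_{B_r}|u|\le c\int_r^{4R}\Big(\frac{\mu_k[u](B_t)}{t^{n-2k}}\Big)^{1/k}\frac{dt}{t}+c\inf_{B_{R/2}}|u|.\]
\end{coro}

\begin{proof}
By the weak-type bound for the maximal function of $\one_{B_{2r}}\mu_k[u]$, there is $y\in B_r$ with $\mu_k[u](B_t(y))\le c(t/r)^n\mu_k[u](B_{2r})$ for all $t\le r$. Apply Proposition~\ref{prop:Lab} at $y$. The integral over $(0,r)$ is at most $c(r^{2k-n}\mu_k[u](B_{2r}))^{1/k}$, which is controlled by the part of the asserted integral over $(2r,4r)$. For the remaining terms use $B_t(y)\subset B_{2t}$ when $t\ge r$, and $B_{R/2}\subset B_R(y)$.
\end{proof}

\subsection{Notion of solution and its existence}

A smooth bounded domain is uniformly $(k-1)$-convex if $\sigma_1,\dots,\sigma_{k-1}$ of the principal curvatures of its boundary are positive.

\begin{prop}[Existence, \cite{TW2,TW3}]\label{prop:exist}
Let $\Omega$ be such a domain, $\vp\in C(\partial\Omega)$, and let $\mu\ge0$ be a finite measure with compact support in $\Omega$. Then there is $u\in\Phi^k(\Omega)$ with $\mu_k[u]=\mu$ and $u(x)\to\vp(y)$ as $x\to y$, for each $y\in\partial\Omega$.
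\end{prop}

Let $h_\vp$ be such a function for $\mu=0$.

\begin{defi}\label{def:dir}
A function $u\in\Phi^k(\Omega)$ solves~\eqref{eq:dir} if $\mu_k[u]=\mu$ and $h_\vp\preceq u\preceq h_\vp$.
\end{defi}

\section{Auxiliary results}\label{sec:aux}

We first compare the gradients of two smooth $k$-convex functions and deduce a Liouville-type property. Then we study the Hessian measure of a maximum, off the common poles and on them.

\subsection{Comparison estimates}\label{ssec:comp}

In this subsection $u,v$ are smooth, negative and $k$-convex. We set
\[s=-(u+v),\qquad \rho=\frac{u}{u+v}\in(0,1),\qquad \eta=sD\rho=\rho\,Dv-(1-\rho)Du,\]
\[H=D^2(u+v),\qquad Q=s\,D\rho\otimes D\rho .\]
With $T_j'(A)[B]=\frac{d}{dt}T_j(A+tB)|_{t=0}$ we define
\[e_j=e_j[u,v]=T_{j-1}(H):Q\quad(1\le j\le k),\qquad S_j=T_j'(H)[Q]\quad(1\le j\le k-1).\]
By~\eqref{garding}, $e_j\ge0$ and the symmetric matrices $S_j$ are positive semidefinite. Note that
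\begin{equation}\label{e1}
e_1=s|D\rho|^2\le\frac{(|Du|+|Dv|)^2}{s},\qquad e_j\le n\,e_1\,\sigma_{j-1}(H).
\end{equation}

\begin{lem}[Weighted energy]\label{lem:energy}
If $u,v$ are defined in $B_{2R}$, then for $1\le j\le k$
\[\int_{B_R}e_j\,dx\le c(n)R^{n-2j}\big((s)_{B_{2R}}\big)^j .\]
\end{lem}

\begin{proof}
The function $W=uv/(u+v)$ satisfies $-s\le W<0$ and $DW=(1-\rho)^2Du+\rho^2Dv$. Therefore
\[D^2W=(1-\rho)^2D^2u+\rho^2D^2v+2Q .\]
So $W$ is $k$-convex and, by~\eqref{garding}, $2e_j\le T_{j-1}(H):D^2W\le\sigma_j(D^2(u+v+W))$. Now apply~\eqref{TWa}.
\end{proof}

\begin{lem}[Divergence]\label{lem:div}
For $1\le j\le k-1$ we have
\[|\dv S_j|\le c(n)\,s^{-1/2}\big(e_{j+1}\,\sigma_j(H)\big)^{1/2}.\]
\end{lem}

\begin{proof}
Subscripts of $\rho$ and $s$ denote partial derivatives. By~\eqref{kron},
\[(S_j)_{a_0c_0}=\frac1{(j-1)!}\,\delta^{a_0a_1\dots a_j}_{c_0c_1\dots c_j}\,\rho_{a_1}\eta_{c_1}H_{a_2c_2}\cdots H_{a_jc_j}.\]
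Apply $\partial_{a_0}$ and sum over $a_0$. The terms in which the derivative falls on $\rho_{a_1}$ or on $H$ vanish, by antisymmetry in the upper indices. Next,
\[\partial_{a_0}\eta_{c_1}=N_{a_0c_1}-\rho_{a_0}s_{c_1},\qquad\text{where }N=\rho\,D^2v-(1-\rho)D^2u .\]
The term containing $\rho_{a_0}\rho_{a_1}$ vanishes for the same reason. Exchanging $a_0$ and $a_1$ in what remains, we get
\[\dv S_j=-T_j'(H)[N]\,D\rho=(1-\rho)\,Z_uD\rho-\rho\,Z_vD\rho,\]
where $Z_u=T_j'(H)[D^2u]$ and $Z_v=T_j'(H)[D^2v]$. These two matrices are positive semidefinite by~\eqref{garding}, and their sum is $jT_j(H)$ by homogeneity. So each of them satisfies
\[|Z D\rho|^2\le\tr Z\,\langle ZD\rho,D\rho\rangle\le j^2(n-j)\,\sigma_j(H)\,\frac{e_{j+1}}{s}.\qedhere\]
\end{proof}

The next lemma is our Young-type splitting. It shows that $S_j$ has the trace, and up to an error the upper bound, of $e_j$ times a projection of rank $n-j$. We write $\|\cdot\|$ for the operator norm and put $\Delta_j=(\|S_j\|-e_j)^+$.

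\begin{lem}[Splitting]\label{lem:split}
For $1\le j\le k-1$ we have $\tr S_j=(n-j)e_j$. Moreover $\Delta_1=0$, and for $2\le j\le k-1$ and all $\delta,L>0$
\[\Delta_j\le c(n)\Big(\delta\,e_{j-1}+\frac{L^{1/2}}{\delta}\big(e_{j+1}\,\sigma_j(H)\big)^{1/2}+L^{1-p}\,e_1^p\,\sigma_{j-1}(H)\Big).\]
\end{lem}

\begin{proof}
We work at a point where $D\rho\ne0$, since otherwise $S_j=0$ and $e_j=0$. Rotate the coordinates so that $D\rho$ points along the first axis. Let $A$ be the $(n-1)\times(n-1)$ matrix obtained by deleting the first row and column of $H$. By~\eqref{kron},
\[S_j=e_1\begin{pmatrix}0&0\\0&T_{j-1}(A)\end{pmatrix},\qquad e_j=e_1\,\sigma_{j-1}(A).\]
This gives $\Delta_1=0$ and, by~\eqref{newton} in dimension $n-1$, the trace formula. Since $S_j\ge0$, it follows that
\begin{equation}\label{D1}
\Delta_j\le n\,e_j .
\end{equation}

Let $j\ge2$ and let $\tau\ge0$ be the least number with $H\ge-\tau I$. Then $A\ge-\tau I$. The matrix $T_{j-2}(A)$ commutes with $A$, and it is positive semidefinite because $S_{j-1}$ is. Hence
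\[T_{j-1}(A)=\sigma_{j-1}(A)I-A\,T_{j-2}(A)\le\big(\sigma_{j-1}(A)+n\tau\,\sigma_{j-2}(A)\big)I .\]
This and Lemma~\ref{lem:alg} give, respectively,
\begin{equation}\label{D2}
\Delta_j\le n\tau\,e_{j-1}\qquad\text{and}\qquad\tau\,e_j\le n\big(e_1\,e_{j+1}\,\sigma_j(H)\big)^{1/2}.
\end{equation}
If $\tau\le\delta$, use the first inequality in~\eqref{D2}. If $\tau>\delta$ and $e_1\le L$, use~\eqref{D1} and the second one. If $e_1>L$, use~\eqref{D1} and~\eqref{e1}.
\end{proof}

\subsection{A Liouville-type property}

The hypothesis below concerns only the region where the functions are bounded. This matters, because the energy may concentrate at the poles.

\begin{prop}\label{prop:liouville}
Let $u_i,v_i$ be smooth, negative and $k$-convex in $B_{R_i}$, where $R_i\to\infty$. Suppose $u_i\to U$ and $v_i\to V$ in $L^1_{loc}(\rn)$, where $U,V\in\Phi^k(\rn)$ and neither vanishes identically. If
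\begin{equation}\label{small}
\int_{B_R\cap\{|u_i+v_i|\le M\}}e_k[u_i,v_i]\,dx\xrightarrow[i\to\infty]{}0\qquad\text{for all }R,M>0,
\end{equation}
then $V$ is a positive constant multiple of $U$.
\end{prop}

\begin{proof}
We use the notation of Section~\ref{ssec:comp} for the pair $u_i,v_i$ and omit the index $i$. Statements on a fixed ball are meant for large $i$.

\medskip
\noindent\textsc{Step 1. Uniform bounds.}
The functions $s$ are positive and superharmonic. Their limit $-(U+V)$ is positive by the minimum principle. By~\eqref{super}, for $R\ge1$ we have $(s)_{B_{2R}}\le(s)_{B_1}\le C$ and $s\ge c(R)>0$ in $B_R$. Lemma~\ref{lem:energy} gives
\begin{equation}\label{growth}
\int_{B_R}e_j\,dx\le CR^{n-2j}\qquad(R\ge1,\ 1\le j\le k),
\end{equation}
with $C$ independent of $R$ and $i$. We also have
\begin{equation}\label{lower}
\int_{B_R}\Big((1+s^p)\,\sigma_j(H)+e_1^p\,\sigma_{j-1}(H)\Big)\,dx\le C(R)\qquad(1\le j\le k-1).
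\end{equation}
For the first term this follows from~\eqref{TWa} and~\eqref{TWb}. For the second, put $f=u+v$ and $g=2u+v$. Then $|Du|+|Dv|\le3(|Df|+|Dg|)$ and $\sigma_{j-1}(H)=\sigma_{j-1}(D^2f)\le\sigma_{j-1}(D^2g)$. So the bound follows from~\eqref{e1}, the lower bound on $s$, and~\eqref{TWc} applied to $f$ and to $g$.

\medskip
\noindent\textsc{Step 2. Removing the restriction on the size.}
Let $1\le j\le k-1$ and assume that~\eqref{small} holds with $e_{j+1}$ in place of $e_k$. We split $B_R$ into $\{s\le M\}$ and $\{s>M\}$. The Cauchy--Schwarz inequality, \eqref{growth} and~\eqref{lower} give
\[\int_{B_R}\big(e_{j+1}\sigma_j(H)\big)^{1/2}dx\le C(R)\Big(\int_{B_R\cap\{s\le M\}}e_{j+1}\,dx\Big)^{1/2}+C(R)M^{-p/2}.\]
Since $M$ is arbitrary, the left-hand side tends to $0$. We insert this in Lemmas~\ref{lem:div} and~\ref{lem:split}. In the latter we let first $i\to\infty$, then $\delta\to0$ and $L\to\infty$. The result is
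\begin{equation}\label{stationary}
\dv S_j\to0\quad\text{and}\quad\Delta_j\to0\qquad\text{in }L^1_{loc}(\rn).
\end{equation}

\medskip
\noindent\textsc{Step 3. Descent.}
Keep the assumption of Step 2. Put $\gamma=n-j-\frac12$ and $\phi(x)=(1+|x|^2)^{-\gamma/2}$. By the trace formula,
\[S_j:D(\phi x)=\phi\Big(\tr S_j-\gamma\frac{\langle S_jx,x\rangle}{1+|x|^2}\Big)\ge\phi\Big(\frac12e_j-\gamma\Delta_j\Big).\]
For $R\ge1$ take $\zeta\in C_c^\infty(B_{2R})$ with $0\le\zeta\le1$, $\zeta=1$ in $B_R$, and $|D\zeta|\le c/R$. Integrating by parts against the vector field $\zeta\phi x$ we obtain
\[\frac12\int_{B_R}\phi\,e_j\,dx\le\int_{B_{2R}}\big(2R\,|\dv S_j|+\gamma\Delta_j\big)\,dx+cR^{-\gamma}\int_{B_{2R}}e_j\,dx .\]
By~\eqref{stationary} and~\eqref{growth},
\[\limsup_{i\to\infty}\int_{B_R}\phi\,e_j\,dx\le CR^{n-2j-\gamma}=CR^{\frac12-j}.\]
The left-hand side is nondecreasing in $R$ and the right-hand side tends to $0$ as $R\to\infty$. Thus $e_j\to0$ in $L^1_{loc}(\rn)$.

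Starting from~\eqref{small} and repeating Steps 2 and 3, we reach $e_1=s|D\rho|^2\to0$ in $L^1_{loc}$. By the lower bound on $s$ and the Poincar\'e inequality, a subsequence of the functions $\rho$ converges a.e.\ to a constant $\rho_0\in[0,1]$. From $(1-\rho)u=\rho v$ we get $(1-\rho_0)U=\rho_0V$. Since $U$ and $V$ are nontrivial, $0<\rho_0<1$.
\end{proof}

\subsection{Preliminary estimates for the maximum}\label{ssec:max}

The first lemma is proved by the device of Demailly's comparison theorem~\cite{Dem}.

\begin{lem}\label{lem:mono}
If $u,w\in\Phi^k(\Omega)$ and $u\le w$, then $\mu_k[u]\ge\mu_k[w]$ on $\{w=-\infty\}$.
\end{lem}

\begin{proof}
Let $0<t<1$ and $M>0$. The function $\max\{u,tw-M\}$ equals $tw-M$ in the open set $\{(1-t)w<-M\}$. Hence its Hessian measure is at least $t^k\one_{\{w=-\infty\}}\mu_k[w]$. As $M\to\infty$ the function tends to $u$ in $L^1_{loc}$. Apply Proposition~\ref{prop:weak} and let $t\to1$.
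\end{proof}

The second lemma is a real counterpart of the locality property in~\cite{BT}. We include a proof, since we need it for unbounded functions.

\begin{lem}\label{lem:finite}
If $u,v\in\Phi^k(\Omega)$, then $\mu_k[\max\{u,v\}]\ge\mu_k[u]$ on $\{u>v\}$.
\end{lem}

\begin{proof}
The claim is local. We work in a ball $\cB\Subset\Omega$ and subtract a common constant, so that $u,v<0$ near $\overline\cB$. Let $u_i\downarrow u$ be negative mollifications.

\medskip
\noindent\textsc{Step 1.} We show that for each compact $K\subset\cB$
\begin{equation}\label{osc}
\lim_{i\to\infty}\ \sup_{l\ge i}\int_K(u_i-u_l)\,\sigma_{k-1}\big(D^2(u_i+u_l)\big)\,dx=0 .
\end{equation}
The expression $T_{k-1}(D^2F):D^2G$ is the coefficient of $t$ in the polynomial $\sigma_k(D^2(F+tG))$. It is therefore a fixed linear combination of the values of this polynomial at $t=0,\dots,k$. By Proposition~\ref{prop:weak}, it converges weakly whenever smooth $k$-convex $F,G$ converge in $L^1_{loc}$, and its limit depends only on their limits.

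Let $f,g\le0$ be smooth and $k$-convex in $\cB$. Then $F(x,y)=f(x)$ and $G(x,y)=e^{g(x)+y}$ are $k$-convex in $\cB\times\R\subset\R^{n+1}$, and
\[T_{k-1}(D^2F):D^2G=e^y\Big(T_{k-1}(D^2f):D^2e^g+e^g\sigma_{k-1}(D^2f)\Big).\]
Consequently $e^g\sigma_{k-1}(D^2f)$ has the same continuity property in $(f,g)$. Given any indices $l=l(i)\ge i$, we use this with $f_i=u_i+u_l$, and with $g=u_i$ and $g=u_l$ in turn. Since $u_i\ge u_l$, we get
\[\int_K(e^{u_i}-e^{u_l})\,\sigma_{k-1}(D^2f_i)\,dx\to0 .\]
Considering separately the cases $u_l\ge-M$ and $u_l<-M$ gives
\[0\le u_i-u_l\le e^M(e^{u_i}-e^{u_l})+M^{1-p}|f_i|^p .\]
Now~\eqref{osc} follows from~\eqref{TWb}, on letting $i\to\infty$ and then $M\to\infty$.

\medskip
\noindent\textsc{Step 2.} We show that for $\zeta\in C_c^\infty(\cB)$ and $\chi\in C([0,1])$
\begin{equation}\label{conv}
\int\zeta^2\chi(e^{u_i})\,d\mu_k[u_i]\to\int\zeta^2\chi(e^u)\,d\mu_k[u].
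\end{equation}
The case of constant $\chi$ is Proposition~\ref{prop:weak}. By the Weierstrass theorem it remains to treat $\chi(t)=t^m$ for integers $m\ge1$. For $i\ge i_0$ we have $e^{mu_i}\le e^{mu_{i_0}}$. Letting $i\to\infty$ and then $i_0\to\infty$ shows that the upper limit in~\eqref{conv} is at most the right-hand side.

For the lower limit we compute, with $\xi=m\zeta Du_i+2D\zeta$,
\[D^2(\zeta^2e^{mu_i})=e^{mu_i}\big(m\zeta^2D^2u_i+\xi\otimes\xi-2D\zeta\otimes D\zeta+2\zeta D^2\zeta\big).\]
Let $\cT$ be the tensor in~\eqref{ibp} for $f=u_i$ and $g=u_l$, where $l\ge i$. By~\eqref{garding} the first two terms in the bracket have nonnegative product with $\cT$, and $\tr\cT\le n\,\sigma_{k-1}(D^2(u_i+u_l))$. Hence~\eqref{ibp} yields
\[\int\zeta^2e^{mu_i}\,d\mu_k[u_i]\ge\int\zeta^2e^{mu_i}\,d\mu_k[u_l]-C(\zeta)\int_{\supp\zeta}(u_i-u_l)\,\sigma_{k-1}\big(D^2(u_i+u_l)\big)\,dx .\]
We let $l\to\infty$, use $u_i\ge u$, and let $i\to\infty$. By~\eqref{osc} this proves~\eqref{conv}.

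\medskip
\noindent\textsc{Step 3.} Fix a rational $a<0$ and consider the open set $O=\cB\cap\{v<a\}$. Let $\zeta\in C_c^\infty(O)$, and let $0\le\chi\le1$ be continuous and vanish on $[0,e^a]$. In the open set $O\cap\{u_i>a\}$ we have $\max\{u_i,v\}=u_i$. Therefore
\[\int\zeta^2\chi(e^{u_i})\,d\mu_k[u_i]\le\int\zeta^2\,d\mu_k[\max\{u_i,v\}].\]
We let $i\to\infty$ and then $\chi\uparrow\one_{(e^a,1]}$. This gives the claim on $\cB\cap\{v<a<u\}$. These countably many sets cover $\cB\cap\{u>v\}$.
\end{proof}

\subsection{Estimates on the set of poles}

\begin{prop}\label{prop:poles}
If $u,v\in\Phi^k(\Omega)$, then $\mu_k[\max\{u,v\}]\ge\mu_k[u]\wedge\mu_k[v]$ on $P=\{u=v=-\infty\}$.
\end{prop}

\begin{proof}
As before, we work in a ball $\cB\Subset\Omega$ and assume $u,v<0$ near $\overline\cB$. Put
\[\nu=\one_{P\cap\cB}\,\big(\mu_k[u]\wedge\mu_k[v]\big),\qquad w_t=\max\{u,tv\}\quad\text{for rational }t\in(0,1].\]
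We must show that $\mu_k[w_1]\ge\nu$.

\medskip
\noindent\textsc{Step 1. The energy measure.}
By Lemma~\ref{lem:energy} the functions $e_k[u_\ve,v_\ve]$ are bounded in $L^1_{loc}(\cB)$. We fix a sequence $\ve\to0$ along which, for every $M\in\mathbb N$,
\[\one_{\{|u_\ve+v_\ve|\le M\}}\,e_k[u_\ve,v_\ve]\,dx\to\cE_M\qquad\text{weakly in }\cB .\]
The measures $\cE_M$ increase with $M$ to a Radon measure $\cE$. The set $\{u+v<-M\}$ is open and contains $P$. On each of its compact subsets $|u_\ve+v_\ve|>M$ for small $\ve$. So $\cE_M(P)=0$ for all $M$, and thus $\cE(P)=0$.

\medskip
\noindent\textsc{Step 2. Choice of a point.}
For a Radon measure $\omega\ge0$ write $\Theta(\omega)=\lim_{r\to0}\omega(B_r(x))/\nu(B_r(x))$. We have $w_1\le w_t$ and $\{w_t=-\infty\}=P$, so Lemma~\ref{lem:mono} gives $\mu_k[w_1]\ge\mu_k[w_t]$ on $P$. By Lemma~\ref{lem:diff}, at $\nu$-a.e.\ $x\in\supp\nu$ all the following limits exist, are finite, and satisfy
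\[\Theta(\cE)=0,\qquad\Theta(\mu_k[u])\ge1,\qquad\Theta(\mu_k[v])\ge1,\qquad\Theta(\mu_k[w_1])\ge\Theta(\mu_k[w_t]).\]
We fix such a point and take it as the origin. We shall prove that for all rational $t\in(0,1)$, with at most one exception,
\begin{equation}\label{claim}
\Theta(\mu_k[w_t])=\Theta(\mu_k[u])\qquad\text{or}\qquad\Theta(\mu_k[w_t])=t^k\,\Theta(\mu_k[v]).
\end{equation}
Then $\Theta(\mu_k[w_1])\ge t^k$ for such $t$, and hence $\Theta(\mu_k[w_1])\ge1$. By Lemma~\ref{lem:diff} this completes the proof.

\medskip
\noindent\textsc{Step 3. Choice of scales.}
Take $R$ so small that $B_{8R}\subset\cB$ and $(\mu_k[u]+\mu_k[v])(B_r)\le C\nu(B_r)$ for $r\le4R$. Set
\[r_i=4^{-i}R,\qquad\alpha_i=\inf_{B_{r_i}}|u|,\qquad\beta_i=\inf_{B_{r_i}}|v|,\qquad\theta_i=\big(r_i^{2k-n}\,\nu(B_{r_i/4})\big)^{1/k}>0 .\]
Since $0\in P$, upper semicontinuity shows that $\alpha_i$ and $\beta_i$ increase to infinity. Corollary~\ref{coro:Lab} gives, with $C$ independent of $I$,
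\[\alpha_I+\beta_I\le C+C\sum_{i=1}^I\theta_i .\]
Hence $\sum_i\theta_i=\infty$, and for infinitely many $i$
\begin{equation}\label{good}
(\alpha_i-\alpha_{i-1})+(\beta_i-\beta_{i-1})\le2C\theta_i .
\end{equation}
From now on $i$ runs through these indices, and we pass to subsequences without relabelling. The functions
\[U_i(y)=\frac{u(r_iy)+\alpha_{i-1}}{\theta_i},\qquad V_i(y)=\frac{v(r_iy)+\beta_{i-1}}{\theta_i}\]
are $k$-convex and nonpositive in $B_4$. By~\eqref{good} and~\eqref{super} they are bounded in $L^1(B_1)$. So we may assume that they converge in $L^1_{loc}(B_1)$ to $k$-convex functions $U_\infty$ and $V_\infty$.

Fix a radially nonincreasing $\zeta\in C_c(B_1)$ with $\zeta=1$ in $B_{1/4}$. By~\eqref{scaling} and $\nu\le\mu_k[u]$,
\[1\le\frac{1}{\nu(B_{r_i/4})}\int\zeta(x/r_i)\,d\nu\le\int\zeta\,d\mu_k[U_i]\le C .\]
We may assume that the middle quotient converges to some $\kappa\in[1,\infty)$. The super-level sets of $\zeta$ are balls centred at the origin. Hence~\eqref{scaling} and Proposition~\ref{prop:weak} give the following rule. If $f\in\{u,v,w_t\}$, $a_i\in\R$ and $F\in\Phi^k(B_1)$, then
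\begin{equation}\label{rule}
\frac{f(r_i\,\cdot)}{\theta_i}+a_i\to F\ \text{ in }L^1_{loc}(B_1)\qquad\Longrightarrow\qquad\int\zeta\,d\mu_k[F]=\kappa\,\Theta(\mu_k[f]).
\end{equation}
Finally, we may assume that $(\alpha_{i-1}+\beta_{i-1})/\theta_i$ either tends to infinity or stays bounded.

\medskip
\noindent\textsc{Step 4. The unbounded case.}
We may assume that $\alpha_{i-1}/(\alpha_{i-1}+\beta_{i-1})\to\rho_0\in[0,1]$. Let $t(1-\rho_0)\ne\rho_0$, which excludes at most one $t$. Then $\Lambda_i=(\alpha_{i-1}-t\beta_{i-1})/\theta_i$ tends to $-\infty$ or to $+\infty$, and
\[\frac{w_t(r_i\,\cdot)+\alpha_{i-1}}{\theta_i}=\max\{U_i,\ tV_i+\Lambda_i\}.\]
If $\Lambda_i\to-\infty$, this function lies between $U_i$ and $\max\{U_i,\Lambda_i\}$, so it converges to $U_\infty$ in $L^1_{loc}(B_1)$. Applying~\eqref{rule} to $w_t$ and to $u$ gives the first alternative in~\eqref{claim}. If $\Lambda_i\to+\infty$, then in the same way $\max\{U_i-\Lambda_i,tV_i\}\to tV_\infty$, and we get the second alternative.

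\medskip
\noindent\textsc{Step 5. The bounded case.}
The negative functions $\widetilde U_i=u(r_i\,\cdot)/\theta_i$ and $\widetilde V_i=v(r_i\,\cdot)/\theta_i$ are defined in $B_{4^i}$ and bounded in $L^1(B_1)$. By~\eqref{super} they are bounded in $L^1_{loc}(\rn)$. We may assume that they converge there to $U,V\in\Phi^k(\rn)$. By~\eqref{rule}, neither limit vanishes identically.

For each $i$ fix an integer $M_i\ge i\theta_i$. Choose $\ve=\ve(i)$ from the sequence of Step 1 so small that two conditions hold. First, the smooth functions $u_i=u_\ve(r_i\,\cdot)/\theta_i$ and $v_i=v_\ve(r_i\,\cdot)/\theta_i$ are within $1/i$ of $\widetilde U_i$ and $\widetilde V_i$ in $L^1(B_{4^i})$. Second, for $N=1,\dots,i$,
\[\int_{B_{Nr_i}\cap\{|u_\ve+v_\ve|\le M_i\}}e_k[u_\ve,v_\ve]\,dx\le\cE(B_{2Nr_i})+\frac1i\,\nu(B_{r_i/4}).\]
The second condition can be met by the definition of $\cE_{M_i}$, because $\cE_{M_i}\le\cE$. Under dilations and multiplication of the pair by a constant, $e_k\,dx$ scales as in~\eqref{scaling}. Hence
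\[\int_{B_N\cap\{|u_i+v_i|\le i\}}e_k[u_i,v_i]\,dx\le\frac{\cE(B_{2Nr_i})}{\nu(B_{2Nr_i})}\cdot\frac{\nu(B_{2Nr_i})}{\nu(B_{r_i/4})}+\frac1i .\]
Fix $N$. The first quotient tends to $\Theta(\cE)=0$. The second is at most $\mu_k[\widetilde U_i](B_{2N})$, which is bounded by Proposition~\ref{prop:weak}. Thus~\eqref{small} holds.

By Proposition~\ref{prop:liouville}, $V$ is a positive multiple of $U$. Therefore $w_t(r_i\,\cdot)/\theta_i$ converges to $\max\{U,tV\}$, which is either $U$ or $tV$. Now~\eqref{rule} gives~\eqref{claim}.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{theo:kato}]
The equality on $P$ follows from Proposition~\ref{prop:poles} and Lemma~\ref{lem:mono}, since $u,v\le w$ and $\{w=-\infty\}=P$. The inequality on $\{u<v\}$ is Lemma~\ref{lem:finite}. For $\delta>0$ we have $\{u\ge v\}\setminus P\subset\{u>v-\delta\}$. So the same lemma gives
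\[\mu_k[\max\{u,v-\delta\}]\ge\one_{\{u\ge v\}\setminus P}\,\mu_k[u].\]
It remains to let $\delta\to0$ and use Proposition~\ref{prop:weak}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:stab}]
Let $\lambda\ge0$, and let $h\in\Phi^k(\Omega)$ satisfy $-\lambda\le h\le0$ and $\mu_k[h]=g\,dx$. We first prove the super-level set estimate
\begin{equation}\label{level}
\int_{\{v-u>\lambda\}}\big(b(x,v)-b(x,u)+g\big)\,dx\le\fm .
\end{equation}
Take $\psi_l$ and $K_l$ from Definition~\ref{def:bdry}. We may assume that $\psi_l\to0$ a.e. Put
\[z=v+\psi_l+h,\qquad E_l=\{u<z\}\subset K_l,\qquad P_l=\{u=z=-\infty\}.\]
By Theorem~\ref{theo:kato},
\[\mu_k[\max\{u,z\}]-\mu_k[u]\ge\one_{E_l}\big(\mu_k[z]-\mu_k[u]\big)-\one_{P_l}\big(\mu_k[u]-\mu_k[z]\big)^+ .\]
We integrate this against a cut-off function $0\le\phi\le1$ equal to $1$ near $K_l$. By~\eqref{mass} the left-hand side contributes zero. Hence
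\[\big(\mu_k[z]-\mu_k[u]\big)(E_l)\le\big(\mu_k[u]-\mu_k[z]\big)^+(P_l).\]
By superadditivity, $\mu_k[z]-\mu_k[u]\ge(b(\cdot,v)-b(\cdot,u)+g)\,dx-(\omega_1-\omega_2)$. The set $P_l$ has Lebesgue measure zero and is disjoint from $E_l$. Therefore
\[\int_{E_l}\big(b(x,v)-b(x,u)+g\big)\,dx\le(\omega_1-\omega_2)(E_l)+(\omega_1-\omega_2)^+(P_l)\le\fm .\]
The integrand is nonnegative on $\{u<v\}$, which contains $E_l$. Almost every point of $\{v-u>\lambda\}$ belongs to $E_l$ for large $l$. So Fatou's lemma gives~\eqref{level}.

For (i) take $\lambda=0$ and $h=0$. For (ii) let $d=\diam\Omega$, fix $x_0\in\Omega$, and take $h=\lambda(d^{-2}|x-x_0|^2-1)$, for which $g\ge\lambda^kd^{-2k}$.

For (iii) let $E\subset\{v-u>\lambda\}$ be compact with $|E|>0$. By Proposition~\ref{prop:exist} there is a $k$-convex $h_E\le0$ in $B_{4d}(x_0)$ with zero boundary values and $\mu_k[h_E]=\one_E\,dx$. Apply (ii) in this ball to the pair $h_E$ and $0$, with $b\equiv0$. For $x\in\Omega$ we get
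\[\inf_{B_d(x)}|h_E|\le c\,d^{2-n/k}|E|^{1/k}\le c|E|^{2/n},\]
since $|E|\le cd^n$. As $k<n/2$, Proposition~\ref{prop:Lab} then gives
\[|h_E(x)|\le c\int_0^\infty\Big(\frac{\min\{t^n,|E|\}}{t^{n-2k}}\Big)^{1/k}\frac{dt}t+c|E|^{2/n}\le c_*|E|^{2/n},\qquad c_*=c_*(n,k).\]
With $h=\lambda h_E/(c_*|E|^{2/n})$, estimate~\eqref{level} yields $\lambda^k|E|^{1-2k/n}\le c_*^k\,\fm$. Taking the supremum over $E$ and $\lambda$ proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:comp}]
Here $\fm=0$, so Theorem~\ref{theo:stab}(ii) gives $v\le u$ a.e. Both functions are subharmonic, hence the inequality holds everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:dir}]
Uniqueness follows from Theorem~\ref{theo:comp} with $b\equiv0$ and the transitivity of $\preceq$. By the same theorem, solutions decrease when the measure increases. Since $k\ge2$, Theorem~\ref{theo:stab}(ii) shows that every solution with zero boundary datum satisfies
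\begin{equation}\label{L1}
u[\omega,0]\le0,\qquad\|u[\omega,0]\|_{L^1(\Omega)}\le C\,\omega(\Omega)^{1/k}.
\end{equation}

\emph{Existence.} Let compact sets $K_l$ increase to $\Omega$. For $i\ge l$, Proposition~\ref{prop:exist} provides $u_i=u[\one_{K_i}\mu,\vp]$ and $\psi_{l,i}=u[\one_{K_i\setminus K_l}\mu,0]$. Both decrease with $i$. Superadditivity and Theorem~\ref{theo:comp} give
\[u_l+\psi_{l,i}\le u_i\le h_\vp .\]
By~\eqref{L1}, the limits $u=\lim_iu_i$ and $\psi_l=\lim_i\psi_{l,i}$ belong to $\Phi^k(\Omega)$, and $\|\psi_l\|_{L^1}\le C\mu(\Omega\setminus K_l)^{1/k}\to0$. By Proposition~\ref{prop:weak}, $\mu_k[u]=\mu$. Outside a compact set we have $u_l\ge h_\vp-1/l$, and so $h_\vp+\psi_l-1/l\le u\le h_\vp$ there. Thus $u$ solves~\eqref{eq:dir}.

\emph{Continuity.} The measures $\omega_i$ have bounded masses and are uniformly tight. Given $l$, choose a compact $K\subset\Omega$ with $\omega_i(\Omega\setminus K)\le l^{-k}$ for all $i$. Put $f_i=u[\one_K\omega_i,0]$ and $\psi_i=u[\one_{\Omega\setminus K}\omega_i,0]$. By Theorem~\ref{theo:comp} and~\eqref{L1},
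\[h_\vp+f_i+\psi_i\le u[\omega_i,\vp]\le h_\vp,\qquad\|f_i\|_{L^1}\le C,\qquad\|\psi_i\|_{L^1}\le C/l .\]
In particular the sequence $u[\omega_i,\vp]$ is relatively compact in $L^1_{loc}$. Let $u$ be a limit point. Then $\mu_k[u]=\mu$ and $u\le h_\vp$.

Let $K'\subset\Omega$ be a compact neighbourhood of $K$. By Proposition~\ref{prop:Lab} the $f_i$ are uniformly bounded near $\partial K'$. Fix a ball $B\Subset\Omega$ and put $g=u[\one_B\,dx,0]$. This function is negative in $\Omega$ and tends to $0$ at $\partial\Omega$. Hence $Ag\le f_i$ near $\partial K'$, for some $A>0$ independent of $i$. Theorem~\ref{theo:comp} in $\Omega\setminus K'$ gives $Ag\le f_i$ in that whole set.

Passing to a further subsequence, we find a nonpositive $\psi\in\Phi^k(\Omega)$ with $\|\psi\|_{L^1}\le C/l$ and $u\ge h_\vp+Ag+\psi$ in $\Omega\setminus K'$. Outside a compact set $Ag\ge-1/l$. Since $l$ is arbitrary, $h_\vp\preceq u$. By uniqueness $u=u[\mu,\vp]$, so the whole sequence converges.
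\end{proof}

\subsection{Remarks}

\begin{rem}
The exponent in Theorem~\ref{theo:stab}(iii) is optimal. In the unit ball take $v=0$ and $u=1-|x|^{2-n/k}$. Then $\mu_k[u]$ is a multiple of the Dirac mass and $u\notin L^{nk/(n-2k)}$. The power $1/k$ of $\fm$ is forced by homogeneity.
\end{rem}

\begin{rem}\label{rem:complex}
In the unit bidisc of $\mathbb C^2$ the functions $\max\{\log|z_1|,2\log|z_2|\}$ and $\max\{2\log|z_1|,\log|z_2|\}$ vanish on the boundary and have the same Monge--Amp\`ere measure, a point mass at the origin. Our argument does not apply to them, because the complex operator is not continuous under $L^1_{loc}$ convergence. We use this continuity in~\eqref{rule}.
\end{rem}

\appendix
\section{Appendix}

\subsection{Symmetric functions}\label{app:alg}

For a symmetric $n\times n$ matrix $A$, let $\sigma_j(A)$ be the $j$-th elementary symmetric function of its eigenvalues, with $\sigma_0=1$. We write $A:B=\tr(AB)$ and
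\[\Gamma_j=\{A:\ \sigma_1(A)\ge0,\dots,\sigma_j(A)\ge0\}.\]
The Newton tensor $T_j(A)=\partial\sigma_{j+1}/\partial A$ is given by
\begin{equation}\label{kron}
T_j(A)_{a_0c_0}=\frac1{j!}\,\delta^{a_0a_1\dots a_j}_{c_0c_1\dots c_j}A_{a_1c_1}\cdots A_{a_jc_j},
\end{equation}
with the generalized Kronecker symbol and summation over repeated indices. It satisfies
\begin{equation}\label{newton}
T_0=I,\qquad T_j(A)=\sigma_j(A)I-A\,T_{j-1}(A),\qquad\tr T_j(A)=(n-j)\sigma_j(A).
\end{equation}
If $A$ is diagonal with entries $\lambda_a$, then $T_j(A)$ is diagonal with entries $\sigma_{j;a}$. Here $\sigma_{j;a}$ is the $j$-th symmetric function of the eigenvalues other than $\lambda_a$.

By G\aa rding's theorem~\cite{Ga}, $\Gamma_j$ is a convex cone containing the positive semidefinite matrices, and the complete polarization of $\sigma_j$ is nonnegative on $\Gamma_j\times\dots\times\Gamma_j$. Evaluating it on copies of $A,B\in\Gamma_k$ and of $\xi\otimes\xi$, we get for $0\le j\le k-1$
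\begin{equation}\label{garding}
\begin{gathered}
T_j(A)\ge0,\qquad T_j'(A)[B]\ge0,\qquad0\le T_j(A):B\le\sigma_{j+1}(A+B),\\
\sigma_{j+1}(A)+\sigma_{j+1}(B)\le\sigma_{j+1}(A+B).
\end{gathered}
\end{equation}
For the same reason, if one eigenvalue of $A\in\Gamma_{j+1}$ is deleted, the symmetric functions of the others are nonnegative up to order $j$. If two are deleted, they are nonnegative up to order $j-1$.

\begin{lem}\label{lem:alg}
Let $2\le j\le k-1$, $H\in\Gamma_{j+1}$, and let $\tau\ge0$ be the least number with $H\ge-\tau I$. Then for every $\xi\in\rn$
\[\tau\,\langle T_{j-1}(H)\xi,\xi\rangle\le n\,|\xi|\,\big(\sigma_j(H)\,\langle T_j(H)\xi,\xi\rangle\big)^{1/2}.\]
\end{lem}

\begin{proof}
We may assume that $\tau>0$ and that $H$ is diagonal with $\lambda_n=-\tau$. We claim that for every index $a$
\begin{equation}\label{diag}
(\tau\sigma_{j-1;a})^2\le(j+1)\,\sigma_{j;a}\,\sigma_{j;n}.
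\end{equation}
For $a=n$ this holds because $0\le\tau\sigma_{j-1;n}=\sigma_{j;n}-\sigma_j\le\sigma_{j;n}$.

For $a\ne n$ let $\sigma_i'$ be the symmetric functions of the eigenvalues other than $\lambda_a$ and $\lambda_n$. Expanding in $\lambda_a,\lambda_n$ and using Newton's inequality $\sigma'_{j-1}\sigma'_{j+1}\le\frac j{j+1}(\sigma_j')^2$, we find
\[\sigma_{j;a}\,\sigma_{j;n}=\sigma_{j+1}\sigma'_{j-1}+(\sigma_j')^2-\sigma'_{j-1}\sigma'_{j+1}\ge\frac{(\sigma_j')^2}{j+1}.\]
Moreover,
\[\sigma_j'=\sigma_{j;a}+\tau\sigma'_{j-1}\ge\tau\sigma'_{j-1}=\tau\big(\sigma_{j-1;a}+\tau\sigma'_{j-2}\big)\ge\tau\sigma_{j-1;a}\ge0 .\]
This proves~\eqref{diag}. Since $\sigma_{j;n}\le\tr T_j(H)\le n\sigma_j$, we obtain $\tau\sigma_{j-1;a}\le n(\sigma_j\,\sigma_{j;a})^{1/2}$. Multiply by $\xi_a^2$, sum over $a$, and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Basics}

If $f\ge0$ is superharmonic in $B_{4R}$, then
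\begin{equation}\label{super}
(f)_{B_R}\le(f)_{B_r}\quad\text{for }r\le R,\qquad\qquad(f)_{B_R}\le2^n\inf_{B_R}f .
\end{equation}
The second inequality is the mean value inequality on $B_{2R}(y)\supset B_R$ for $y\in B_R$.

\begin{lem}[Differentiation of measures, {\cite[Chapter~2]{Mat}}]\label{lem:diff}
Let $\omega,\nu$ be nonnegative Radon measures on an open subset of $\rn$. For $\nu$-a.e.\ $x$ the limit $\lim_{r\to0}\omega(B_r(x))/\nu(B_r(x))$ exists and is finite. It is the density of the part of $\omega$ that is absolutely continuous with respect to $\nu$.
\end{lem}

\end{document}
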